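# Lipschitz rigidity and limit sets for nonlinear hyperbolic Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ and $\hat C$ be $\mathcal C^r$ hyperbolic Cantor sets, $r\ge2$, of the same dimension $d$, with $C$ nonlinear. Suppose a Lipschitz map takes part of $C$ onto a subset of $\hat C$ of positive $d$-dimensional measure. We show that an affine copy of some limit set of $C$ is then an open subset of a limit set of $\hat C$. For the two-branch sets of Sullivan and Bedford–Fisher this gives a rigidity theorem: a $\mathcal C^r$ diffeomorphism of the interval carries $C$ onto $\hat C$. The Lipschitz map need not be injective, monotone, or related to the dynamics. The hypotheses are sharp. If $2\le r\le\infty$ and nonlinearity fails, or if $\mathcal C^2$ is weakened to $\mathcal C^{1+1}$, the bi-Lipschitz class of a two-branch set always contains uncountably many $\mathcal C^1$ classes.

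## Introduction

Suppose a hyperbolic Cantor set is given only as a metric space, up to bi-Lipschitz equivalence, with its dynamics and its order forgotten. How much of its differentiable structure can be recovered? For a self-similar set the answer is very little, since its pieces can be moved apart or permuted without changing the bi-Lipschitz type. We will see that a nonlinear set is determined up to diffeomorphism.

The starting point is the rigidity theorem of Sullivan [Su 1] and Bedford and Fisher [BF, Theorem 7.5]: if two $\mathcal C^r$ hyperbolic Cantor sets are $\mathcal C^1$ conjugate, they are $\mathcal C^r$ conjugate. The map in this hypothesis is differentiable, invertible, order-preserving, and commutes with the dynamics. Our aim is to obtain smooth equivalence from a map with none of these properties.

### Conjugacies and Lipschitz maps

Przytycki and Tangerman [PT] gave another proof of the rigidity theorem. For nonlinear analytic systems, Sullivan [Su 2] and Mauldin, Przytycki and Urbański [MPU] showed that much weaker regularity of the conjugacy suffices. Gogolev and Rodriguez Hertz [GR] have results of this kind for smooth expanding maps. In the other direction, Algom, Ben Ovadia, Rodriguez Hertz and Shannon [ABRS] constructed smooth systems which have constant derivative on the Cantor set but are not smoothly conjugate to self-similar ones. These results all concern conjugacies.

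Maps which ignore the dynamics have been studied mostly between self-similar sets, beginning with Cooper and Pignataro [CP] and Falconer and Marsh [FM]. Balka and Keleti [BK] and Ruan and Xiao [RX] showed that a Lipschitz surjection between separated self-similar sets of equal dimension forces bi-Lipschitz equivalence if one set has all its ratios equal. Without that condition this is false [RX], [G]. For self-conformal sets, Llorente and Mattila [LM] passed from a bi-Lipschitz map on a set of positive measure to a bi-Lipschitz embedding, and to an equivalence when the target has two branches. The conclusions in this line of work remain in the Lipschitz category.

### Summary of results

Call $C$ *nonlinear* if no $\mathcal C^2$ change of coordinates makes the second derivatives of all its branches vanish on the Cantor set. The main result is Theorem 2.1. In the setting of [BF] it says:

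*If $C$ and $\hat C$ are $\mathcal C^r$, $r\ge2$, of the same dimension $d$, if $C$ is nonlinear, and if some Lipschitz image in $\hat C$ of a subset of $C$ has positive $H^d$ measure, then $C$ and $\hat C$ are $\mathcal C^r$ diffeomorphic.*

With more branches we get a $\mathcal C^r$ diffeomorphism onto an open subset of $\hat C$, and global bi-Lipschitz equivalence. Corollary 6.4 extends the highest smoothness theorem [BF, Theorem 7.4] from the conjugacy class to the bi-Lipschitz class.

Theorem 7.1 shows that nonlinearity is necessary for this rigidity when $2\le r\le\infty$, and that in class $\mathcal C^{1+1}$ no set is rigid. Nor can Lipschitz maps be replaced by Hölder maps, since by a theorem of Xi [X] sets of equal dimension are bi-Hölder equivalent with every exponent below $1$.

As a supplement, Theorem 6.3 shows that a $\mathcal C^1$ diffeomorphism between two $\mathcal C^r$ sets is itself $\mathcal C^r$ on the Cantor set, whether or not it is a conjugacy. This needs neither nonlinearity nor $r\geq 2$. Rigidity is sometimes quoted in this form (see [ABRS]), though the proof in [BF] is for conjugacies.

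The proof of the main theorem runs as follows. Among Lipschitz maps between limit sets we select those whose images have the largest normalized measure. These have explicit Jacobians and form compact families (§4). We then show that two nearby extremal maps must *coincide* on a set of positive measure (§5). Wherever they separate, they produce two small subsets of $C$ of almost exactly equal measure, and nonlinearity makes that rare (§3). Equating the two Jacobians gives an equation which can be solved for the map, and the solution is $\mathcal C^1$. Magnifying it gives an affine map (§6).

Several ingredients are borrowed. Limit sets and their charts come from [Su 1] and [BF]. Lemma 2.2 is Dolgopyat's uniform non-integrability, derived from nonlinearity as in [ARW]. The use of extremal, measure-linear maps goes back to [CP], [FM] and [DS], and §4 adapts to limit sets what [RX] and [G] do for self-similar sets. Recovering a map from matching Jacobians is the idea of [Su 2] and [GR]. The density and regrouping arguments of §6 follow [LM] and [DWXX]. The new steps are Propositions 3.1 and 5.1, which supply matching Jacobians when there is no conjugacy.

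## §1. Hyperbolic Cantor sets and their limit sets

### §1.1. Cylinders and measures

Let $I=[0,1]$. The smoothness $r$ may be $k+\gamma$ (with $k\ge1$, $0<\gamma\le1$), an integer $k\ge2$, $\infty$ or $\omega$. As in [BF], $\mathcal C^{1+1}$ is distinguished from $\mathcal C^2$, and "$r\ge2$" excludes exactly the classes $1+\gamma$. Embeddings of class $\mathcal C^1$ or better have nowhere vanishing derivative. We write $\lesssim$ and $\asymp$ for inequality and equality up to positive multiplicative constants.

A **$\mathcal C^r$ hyperbolic Cantor set** is the attractor $C\ni0,1$ of $p\ge2$ embeddings $\varphi_0,\dots,\varphi_{p-1}:I\to I$ of class $\mathcal C^r$ with disjoint images, such that $|D\varphi_w|\lesssim\beta^{|w|}$ for some $\beta<1$. Here $\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_n}$ for a word $w$ of length $|w|=n$. We call $C$ **binary** if $p=2$, $\varphi_0(0)=0$ and $\varphi_1(1)=1$. These are the sets of [BF].

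Put $I_w=\varphi_w(I)$, and call $C_w=\varphi_w(C)$ a **cylinder** of length $|w|$. Its **children** are the cylinders $C_{wi}$. For $x\in C$, let $x|n$ be the word of length $n$ with $x\in C_{x|n}$. Fix $\alpha\in(0,1)$ with $|D\varphi_i|\ge\alpha$. Bounded distortion gives
$$|D\varphi_w|\asymp|I_w|,\qquad |I_{wu}|\asymp|I_w||I_u|,\qquad \alpha^{|w|}\le|I_w|\lesssim\beta^{|w|}.$$
It also gives $|x-x'|\asymp|I_w|$ when $C_w$ is the smallest cylinder containing $x\neq x'$. In particular $\operatorname{dist}(C_w,C\setminus C_w)\gtrsim|I_w|$.

Let $d\in(0,1)$ be the dimension of $C$ and let $\mu=H^d|_C$. By the Bowen–Ruelle theory (see [BF, §1.1]), $\mu(C_w)\asymp|I_w|^d$, and there is an ergodic shift-invariant probability measure $\nu\asymp\mu$.

Hats denote the corresponding objects for a second set $\hat C$. We take $\alpha,\beta$ to serve for both.

### §1.2. Limit sets

A **past** is a sequence $y=(\dots y_{-2}y_{-1})$ of symbols. The pasts form a compact space, Sullivan's dual Cantor set. Appending a word $w$ to $y$ gives the past $yw$. Let $\Phi_w$ be $\varphi_w$ followed by the affine map for which the composition fixes $0$ and $1$.

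**Theorem 1.1** ([BF, Theorems 5.9 and 6.1, with their proofs]). *The maps $\Phi_{y_{-n}\dots y_{-1}}$ converge in $\mathcal C^1$, uniformly in $y$, to a $\mathcal C^r$ diffeomorphism $\Phi^y$ of $I$. For finite $r$ the maps $\Phi_w$ are bounded in $\mathcal C^r$.*

The number and orientation of the branches play no part in the proof. Integer $r$ is not listed in [BF]. For that case, differentiate
$$\log|D\varphi_w|=\sum_{i=1}^n\log|D\varphi_{w_i}|\circ\varphi_{w_{i+1}\dots w_n}.$$
Induction on $j$ gives $D^j\varphi_w=O(|I_w|)$ for $1\le j\le r$. So the derivatives of orders $1,\dots,r-1$ of the $i$th term are $O(\beta^{n-i})$, and the convergence holds in $\mathcal C^r$, uniformly in $y$.

The sets $C^y=\Phi^y(C)$ are the **limit sets** of $C$. The construction gives $D\Phi^y\asymp1$ and
$$\Phi^y\circ\varphi_w=A^y_w\circ\Phi^{yw},\qquad A^y_w\text{ affine},\quad|DA^y_w|\asymp|I_w|.\tag{1.1}$$
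For $E\subseteq C$ put
$$\mu^y(E)=H^d(\Phi^yE)=\int_E(D\Phi^y)^d\,d\mu .$$
When $r\ge2$, the function $N^y(x)=D\log D\Phi^y(x)$ is continuous in $(y,x)$, and (1.1) implies
$$N^{yw}-N^{y'w}=\big((N^y-N^{y'})\circ\varphi_w\big)\,D\varphi_w.\tag{1.2}$$

## §2. Statement of the theorem; nonlinearity

Let $r\ge2$. Call $C$ **flat** if $D^2\varphi_i=0$ on $C$ for all $i$; the term in [ARW] and [ABRS] is "linear". Call $C$ **nonlinear** if it is not $\mathcal C^2$ conjugate to a flat set.

**Theorem 2.1 (Lipschitz rigidity).** *Let $C$ and $\hat C$ be $\mathcal C^r$ hyperbolic Cantor sets, $r\ge2$, with $C$ nonlinear. The following are equivalent.*

*(i) The sets have the same dimension $d$, and there are $X\subseteq C$ and a Lipschitz map $f:X\to\hat C$ with $H^d(fX)>0$.*

*(ii) An affine image of some limit set of $C$ is a relatively open subset of a limit set of $\hat C$.*

*(iii) A $\mathcal C^r$ embedding $I\to I$ takes $C$ onto a relatively open subset of $\hat C$.*

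*(iv) $C$ and $\hat C$ are bi-Lipschitz homeomorphic.*

*If $\hat C$ is binary, they are also equivalent to:*

*(v) A $\mathcal C^r$ diffeomorphism of $I$ takes $C$ onto $\hat C$.*

When $r=\omega$, the map in (v), and later the one in Theorem 6.3, is understood to be analytic near $C$ and $\mathcal C^\infty$ on $I$.

The proof is completed in §6. Nonlinearity enters through the following lemma.

**Lemma 2.2.** *If $N^y|_C$ is independent of $y$, each $\Phi^y$ conjugates $C$ to a flat set. Otherwise $C$ is nonlinear, and there are $c>0$ and words $a,b$ of equal length such that*
$$|N^{yau}-N^{y'bu}|\ge c\,\alpha^{|u|}\quad\text{on }I\tag{2.1}$$
*for all pasts $y,y'$ and all words $u$.*

*Proof.* By (1.1), $\Phi^y\varphi_i(\Phi^y)^{-1}=A^y_i\Phi^{yi}(\Phi^y)^{-1}$. The second derivative of this map vanishes at $\Phi^y(x)$ exactly when $N^{yi}(x)=N^y(x)$. This proves the first statement.

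Conversely, let $g$ be a $\mathcal C^2$ conjugacy to a flat set, and put $N=D\log|Dg|$. Each $g\varphi_wg^{-1}$ has zero second derivative on $g(C)$, so
$$D\log|D\varphi_w|=N-(N\circ\varphi_w)D\varphi_w\quad\text{on }C.$$
In the limit, $N^y=N$ on $C$ for every $y$.

Now suppose $N^{y_1}\ne N^{y_2}$ at a point of $C$. Then they differ throughout some $I_w$, and by (1.2) $N^{y_1w}-N^{y_2w}$ has no zero in $I$. Let $a,b$ be sufficiently long final blocks of $y_1w,y_2w$, of equal length. Continuity gives (2.1) for empty $u$, and (1.2) gives it for all $u$. ∎

For example, if $\varphi_0$ is affine and $D^2\varphi_1$ is nonzero at one point of $C$, then $C$ is nonlinear. Indeed $N^{\dots000}=0$, while $N^{\dots001}=D^2\varphi_1/D\varphi_1$.

Throughout §§3–5 we assume the hypotheses of Theorem 2.1, together with (i).

## §3. Resonances

In the middle-third set, the two children of any cylinder have equal measure. In a nonlinear set even approximate equalities of this kind are rare.

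Fix $M\ge1$. A word $w$ of length $n$ is **$M$-resonant** if there are nonempty sets $B_1,B_2\subseteq C_w$ with disjoint convex hulls, each a union of at most $M$ cylinders of length at most $n+n^{2/3}$, such that
$$\left|\log\frac{\mu(B_1)}{\mu(B_2)}\right|\le\beta^{n/2}.$$

**Proposition 3.1.** *The sum of $\mu(C_w)$ over all $M$-resonant words $w$ is finite.*

*Proof.* Let $n$ be large, and write $B_i=\varphi_w(E_i)$. Each $E_i$ is a union of at most $M$ cylinders of length at most $n^{2/3}$. So there are at most $\exp O(n^{2/3})$ possible pairs $(E_1,E_2)$, and their convex hulls are at distance $\gtrsim\alpha^{n^{2/3}}$. It suffices to show that the words which are resonant through a given pair have exponentially small total measure, uniformly in the pair.

Fix the pair and a past $y_0$, and put
$$\Lambda(y)=\log\frac{\mu^y(E_1)}{\mu^y(E_2)}.$$
By (1.1), and since $\log D\Phi^{y_0}$ is Lipschitz,
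$$\Lambda(y_0w)=\log\frac{\mu^{y_0}(B_1)}{\mu^{y_0}(B_2)}=\log\frac{\mu(B_1)}{\mu(B_2)}+O(\beta^n).$$
The words in question therefore belong to
$$W=\{w:|w|=n,\ |\Lambda(y_0w)|\le2\beta^{n/2}\}.$$

Given pasts $y,y'$, let $\psi=\log D\Phi^y-\log D\Phi^{y'}$. The density of $\mu^y$ with respect to $\mu^{y'}$ is $\exp(d\cdot\psi)$. By the intermediate value theorem,
$$\Lambda(y)-\Lambda(y')=d\cdot(\psi(x_1)-\psi(x_2))$$
for some $x_i$ in the convex hull of $E_i$. If $y$ ends in $au$ and $y'$ ends in $bu$, then (2.1) gives
$$|\Lambda(y)-\Lambda(y')|\gtrsim\alpha^{|u|+n^{2/3}}.$$
Choose $\eta\in(0,1)$ with $\alpha^\eta>\beta^{1/2}$. For $|u|\le\eta n$ and $n$ large, this difference exceeds $4\beta^{n/2}$. Hence *for each such $u$, at least one of $au$, $bu$ is not a final block of any word of $W$.*

Let $m=|a|=|b|$. Let $s_j$ be the sum of $\nu(C_u)$ over the distinct final blocks $u$ of length $jm$ of words of $W$. By invariance,
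$$\nu(C_u)=\sum_{|u'|=m}\nu(C_{u'u}),$$
and each term is at least $\kappa\nu(C_u)$ for a constant $\kappa>0$. Thus $s_{j+1}\le(1-\kappa)s_j$ whenever $(j+1)m\le\eta n$. Using invariance again,
$$\sum_{w\in W}\nu(C_w)\le s_{\lfloor\eta n/m\rfloor}\le(1-\kappa)^{\lfloor\eta n/m\rfloor}.$$
Since $\mu\asymp\nu$, this is the required bound. ∎

## §4. Extremal maps between limit sets

A **triple** $T=(y,\hat y,f)$ consists of a past for $C$, a past for $\hat C$, and a nonconstant Lipschitz map $f:C\to\hat C$. Triples converge when the pasts converge and the maps converge uniformly. Let $\ell(T)$ be the Lipschitz constant of
$$F_T=\hat\Phi^{\hat y}\circ f\circ(\Phi^y)^{-1}:C^y\to\hat C^{\hat y}.$$
It is comparable to the Lipschitz constant of $f$, and is lower semicontinuous in $T$. Put
$$q(T)=\frac{\hat\mu^{\hat y}(fC)}{\ell(T)^d\,\mu^y(C)}\le1,\qquad\Theta=\sup_Tq(T).$$
Call $T$ **extremal** if $q(T)=\Theta$. Let $\mathcal E_L$ be the set of extremal triples with $L^{-1}\le\ell(T)\le L$.

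If $f$ is nonconstant on $C_w$ and $f(C_w)\subseteq\hat C_v$, define the **renormalization**
$$T_{w,v}=(yw,\ \hat yv,\ \hat\varphi_v^{-1}f\varphi_w).$$
By (1.1), $F_{T_{w,v}}=(\hat A^{\hat y}_v)^{-1}F_TA^y_w$. This is the restriction of $F_T$ to $\Phi^y(C_w)$ in new affine coordinates. Such coordinate changes do not affect the ratio defining $q$.

For $E\subseteq\hat C$, let $[E]_k$ be the union of the cylinders of length $k$ which meet $E$. The set $[fC]_k$ is a locally constant function of $f$, and it decreases to $fC$ as $k\to\infty$. Hence $\hat\mu^{\hat y}(fC)$ is upper semicontinuous in $T$.

**Lemma 4.1.** *We have $\Theta>0$, and extremal triples exist. Each $\mathcal E_L$ is compact, and $\ell$ is continuous on it.*

*Proof.* Extend the map in (i) to the closure of $X$, so that $X$ may be assumed closed. For each cylinder $C_w$ meeting $X$, choose $x_w\in C_w\cap X$. Retract $C$ onto $X$ by sending $x\notin X$ to $x_w$, where $C_w$ is the smallest cylinder containing $x$ and meeting $X$. Every cylinder is either mapped into itself or collapsed to a point, so the retraction is Lipschitz. Composing gives a triple with $q>0$.

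Suppose $q(T_n)\to\Theta$ and $L^{-1}\le\ell(T_n)\le L$. By Arzelà–Ascoli, along a subsequence $T_n\to T=(y,\hat y,f)$ and $\ell(T_n)\to\ell_\infty$. Semicontinuity gives
$$\hat\mu^{\hat y}(fC)\ge\Theta\,\ell_\infty^d\,\mu^y(C)>0,\qquad\ell(T)\le\ell_\infty .$$
So $f$ is nonconstant. Since $q(T)\le\Theta$, it follows that $T$ is extremal and $\ell(T)=\ell_\infty$. This proves compactness and continuity.

Call a triple **reduced** if $fC$ lies in no cylinder of length one. A reduced triple satisfies
$$1\lesssim\ell(T)^d\lesssim1/q(T).\tag{4.1}$$
Any triple can be made reduced, without changing $q$, by passing to some $T_{\emptyset,v}$. So the previous paragraph applies to a maximizing sequence of reduced triples, and gives existence. ∎

**Lemma 4.2.** *Let $T=(y,\hat y,f)$ be extremal. For every Borel set $E\subseteq C$,*
$$\hat\mu(fE)=\int_EJ_T\,d\mu,\qquad J_T(x)=\Theta\left(\frac{\ell(T)\,D\Phi^y(x)}{D\hat\Phi^{\hat y}(fx)}\right)^d.\tag{4.2}$$
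*Every renormalization of $T$ is extremal, and*
$$\ell(T_{w,v})\asymp\ell(T)\,|I_w|/|\hat I_v|.\tag{4.3}$$

*Proof.* Since $q(T_{w,\emptyset})\le\Theta$, the inequality
$$\hat\mu^{\hat y}(fE)\le\Theta\,\ell(T)^d\mu^y(E)$$
holds for $E=C_w$; it is trivial if $f$ is constant there. It passes to open sets by subadditivity, and to Borel sets by outer regularity. (Their images are analytic, hence measurable.) Equality holds for $E=C$. Applying the inequality to $E$ and to $C\setminus E$, we get equality for every $E$.

Replacing $E$ by $E\cap f^{-1}B$ shows that $f$ pushes $\Theta\ell(T)^d\mu^y|_E$ forward to $\hat\mu^{\hat y}|_{fE}$. Integrating $(D\hat\Phi^{\hat y})^{-d}$ gives (4.2).

Equality for $E=C_w$, together with $q(T_{w,v})\le\Theta$, forces the restriction of $F_T$ to $\Phi^y(C_w)$ to have Lipschitz constant exactly $\ell(T)$. The remaining assertions follow. ∎

From here to the end of §5, constants may depend on $L$. For $T\in\mathcal E_L$ we have $J_T\asymp1$, and $\log J_T$ has bounded Lipschitz constant. By (4.2), images of disjoint Borel sets overlap in a null set, and
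$$\mu(f^{-1}B)\asymp\hat\mu(B\cap fC).\tag{4.4}$$

The separation of cylinders gives $c_L\in(0,1)$ with the following property. If $T\in\mathcal E_L$, $|I_w|\le c_L|\hat I_v|$, and $f(C_w)$ meets $\hat C_v$, then $f(C_w)$ lies in a single child of $\hat C_v$.

The maximal cylinders with $|I_w|\le c_L|\hat I_v|$ form a partition of $C$ which does not depend on $f$. Those lying in $f^{-1}\hat C_v$ are the **pieces over $v$**. Their union is $f^{-1}\hat C_v$, and each has $|I_w|\asymp|\hat I_v|$. By (4.4) there are at most $M=M(L)$ of them. By (4.3) the corresponding triples $T_{w,v}$ lie in $\mathcal E_{L'}$, for some $L'=L'(L)$.

A cylinder $V\subseteq\hat C_v$ is **pure over $v$** if it meets the image of at most one piece over $v$. Although $f$ need not be injective, most small cylinders are pure.

**Lemma 4.3.** *Given $L$ and $\varepsilon>0$, there is $k\ge1$ such that for all $T\in\mathcal E_L$ and all $v$, the cylinders of length $|v|+k$ in $\hat C_v$ which are not pure over $v$ have total measure at most $\varepsilon\hat\mu(\hat C_v)$.*

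*Proof.* On the compact set $\mathcal E_{L'}$, the functions
$$T\mapsto\hat\mu^{\hat y}([fC]_k\setminus fC)=\hat\mu^{\hat y}([fC]_k)-\Theta\ell(T)^d\mu^y(C)$$
are continuous and decrease to $0$. By Dini's theorem they do so uniformly. Apply this to the triples $T_{w,v}$ and map back by $\hat\varphi_v$. For a suitable $k$, every piece $Q$ over every $v$ then satisfies
$$\hat\mu\big([fQ]_{|v|+k}\setminus fQ\big)\le\varepsilon\hat\mu(\hat C_v)/M.$$
Suppose a cylinder of length $|v|+k$ meets the images of two pieces. Almost every point of it lies outside one of these two images, and hence in one of the at most $M$ sets just estimated. ∎

**Lemma 4.4.** *There are $L$, a cylinder $\hat C_u$, and an infinite sequence $T_j=(y_j,\hat y_j,f_j)$ in $\mathcal E_L$, such that every $f_j(C)$ contains $\hat C_u$, and $N^{y_i}-N^{y_j}$ has no zero in $I$ when $i\ne j$.*

*Proof.* We first find one extremal map whose image contains a cylinder. Take any extremal triple. By the martingale theorem there is $z\in\hat C$ such that the relative measure of $fC$ in $\hat C_{z|n}$ tends to $1$. Consider the triples $T_{w,z|n}$, where $C_w$ runs over the pieces over $z|n$. Along a subsequence their number is constant and each converges to an extremal triple.

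The union of their images has measure tending to $\hat\mu(\hat C)$, so it eventually meets any given cylinder. The finitely many closed images of the limit maps therefore cover $\hat C$, and one of them has interior.

So let $T=(y,\hat y,f)$ be extremal with $\hat C_{v_0}\subseteq fC$. Choose $w_0$ with $f(C_{w_0})\subseteq\hat C_{v_0}$. With $a,b$ from Lemma 2.2, put $w_j=w_0ba^j$ for $j\ge1$. Let $\hat C_{v_j}$ be the smallest cylinder containing $f(C_{w_j})$, and put $T_j=T_{w_j,v_j}$.

These triples are extremal and reduced, so by (4.1) they lie in one $\mathcal E_L$. If $i<j$, then $y_i$ ends in $ba^i$ and $y_j$ ends in $aa^i$. So (2.1) gives the last assertion.

By (4.3), $|I_{w_j}|\asymp|\hat I_{v_j}|$, and hence $\hat\mu(fC_{w_j})\gtrsim\hat\mu(\hat C_{v_j})$. Lemma 4.3, applied to $T$, gives words $u_j$ of a fixed length such that $V_j=\hat C_{v_ju_j}$ meets $f(C_{w_j})$ and is pure over $v_j$.

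The cylinder $C_{w_j}$ is not mapped into a single child of $\hat C_{v_j}$. So it is not contained in a piece over $v_j$, and must be a union of such pieces. Purity now gives $f^{-1}V_j\subseteq C_{w_j}$. Since $V_j\subseteq\hat C_{v_0}\subseteq fC$, we get $V_j\subseteq f(C_{w_j})$, that is, $\hat C_{u_j}\subseteq f_j(C)$. Pass to a subsequence on which $u_j$ is constant. ∎

## §5. Coincidence of nearby extremal maps

**Proposition 5.1.** *Given $L$ and a cylinder $\hat C_u$, there is $n_0$ with the following property. Let $T_1,T_2\in\mathcal E_L$ have maps $f_1,f_2$ whose images both contain $\hat C_u$. If $f_1(x)|n_0=f_2(x)|n_0$ for all $x\in C$, then $\mu\{f_1=f_2\}>0$.*

*Proof.* By (4.2), we can choose $\varepsilon\le\frac12$ so that, for all triples in $\mathcal E_L$ and all $v$, every piece over $v$ has image of measure greater than $2\varepsilon\hat\mu(\hat C_v)$. Take $k$ from Lemma 4.3. Both numbers depend only on $L$. Let $n_0\ge|u|$ be large.

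Put $U=f_1^{-1}\hat C_u$. Suppose $x\in U$ and $z=f_1(x)\ne f_2(x)$. The preimages of $\hat C_{z|n}$ under the two maps agree for $n=n_0$, and differ for large $n$. Choose $n\ge n_0$ such that they agree at $n$ and differ at $n+1$. Write
$$v=z|n,\qquad P=f_1^{-1}\hat C_v=f_2^{-1}\hat C_v\ni x.$$
Note that $\hat C_v\subseteq\hat C_u$ lies in both images.

*Step 1: two sets of nearly equal measure.* The two maps have the same pieces over $v$, and they send some piece $Q$ into different children of $\hat C_v$. By the choice of $\varepsilon$, some cylinder $V$ of length $n+k$ meets $f_1Q$ and is pure over $v$ for both maps.

Put $B_i=f_i^{-1}V$. These sets are nonempty. The set $B_1$ lies in $Q$. The set $B_2$ also lies in a single piece, which is not $Q$ because $f_2Q$ misses $V$. So $B_1$ and $B_2$ have disjoint convex hulls. Each $B_i$ is the union of the pieces of $f_i$ over the word defining $V$, hence of at most $M$ cylinders of diameter $\asymp|\hat I_v|$.

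Since $f_iB_i=V$ and $f_iP=\hat C_v$, formula (4.2) gives
$$\frac{\int_{B_i}J_{T_i}\,d\mu}{\int_PJ_{T_i}\,d\mu}=\frac{\hat\mu(V)}{\hat\mu(\hat C_v)}\qquad(i=1,2).$$
As $\log J_{T_i}$ is Lipschitz, we conclude that
$$\left|\log\frac{\mu(B_1)}{\mu(B_2)}\right|\lesssim\operatorname{diam}P.\tag{5.1}$$

*Step 2: the set $P$ is usually small.* Let $j_n=\lceil\sqrt n\,\rceil$. We may assume $kj_n\le n/2$. Let $Z_n$ be the set of $z'\in\hat C$ such that, for every $i=1,\dots,j_n$, the cylinder $\hat C_{z'|(n-ik+k)}$ is not pure over $z'|(n-ik)$ for $f_1$. Applying Lemma 4.3 at these $j_n$ successive levels gives
$$\hat\mu(Z_n)\le2^{-j_n}\hat\mu(\hat C).$$
If $z\notin Z_n$, then $P$ lies in a single piece $C_w$ over $z|n'$, for some $n'$ with $n-kj_n\le n'<n$.

*Step 3: resonance.* Assume $z\notin Z_n$. Then
$$\alpha^{|w|}\le|I_w|\asymp|\hat I_{z|n'}|\lesssim\beta^{n/2},$$
so $|w|\ge c'n$ for a constant $c'>0$.

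The cylinders making up $B_1$ and $B_2$ lie in $C_w$ and have diameter $\asymp|\hat I_v|\gtrsim\alpha^{kj_n}|I_w|$. Their lengths are therefore at most $|w|+O(\sqrt n)$. The right side of (5.1) is $O(\beta^{|w|})$. So if $n_0$ is large enough in terms of $L$, the word $w$ is $M$-resonant.

We have shown that
$$\{x\in U:f_1(x)\ne f_2(x)\}\subseteq\bigcup_{n\ge n_0}f_1^{-1}Z_n\ \cup\bigcup_{\substack{w\ M\text{-resonant}\\|w|\ge c'n_0}}C_w.$$
By (4.4) and Proposition 3.1, the measure of the right side tends to $0$ as $n_0\to\infty$, uniformly in $T_1,T_2$. On the other hand $\mu(U)\gtrsim\hat\mu(\hat C_u)$ by (4.4). ∎

**Corollary 5.2.** *There is a $\mathcal C^1$ diffeomorphism $g$ between open subintervals of $I$ with $\mu(C\cap g^{-1}\hat C)>0$.*

*Proof.* By compactness, two terms of the sequence in Lemma 4.4 satisfy the hypothesis of Proposition 5.1. Call them $T_1$ and $T_2$. Let $E$ be the support of the restriction of $\mu$ to the closed set $\{f_1=f_2\}$. It is nonempty, and it has no isolated points since $\mu$ has no atoms.

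By (4.2), $J_{T_1}$ and $J_{T_2}$ have the same integral over every Borel subset of $E$. Being continuous, they agree on $E$. This says that
$$\hat\psi(f_1x)=\psi(x)\qquad(x\in E),$$
where
$$\psi=\log\frac{\ell(T_1)D\Phi^{y_1}}{\ell(T_2)D\Phi^{y_2}},\qquad\hat\psi=\log\frac{D\hat\Phi^{\hat y_1}}{D\hat\Phi^{\hat y_2}}.$$
Both functions are $\mathcal C^1$ on $I$, and $D\psi=N^{y_1}-N^{y_2}$ has no zero. In particular $f_1$ is injective on $E$, so we can choose $x\in E$ with $x,f_1x\in(0,1)$. For $x'\in E$,
$$|\hat\psi(f_1x')-\hat\psi(f_1x)|\gtrsim|x'-x|\gtrsim|f_1x'-f_1x|.$$
Letting $x'\to x$ shows that $D\hat\psi(f_1x)\ne0$. With the local inverse of $\hat\psi$, the map $g=\hat\psi^{-1}\circ\psi$ is thus a $\mathcal C^1$ diffeomorphism near $x$. It agrees with $f_1$ on a neighborhood of $x$ in $E$, and this neighborhood has positive measure. ∎

## §6. Smoothness, and rigidity

A **limit embedding** is a map $e=(\hat\Phi^{\hat y})^{-1}\circ A\circ\Phi^y$, where $A:I\to I$ is affine and nonconstant. Limit embeddings are $\mathcal C^r$, by Theorem 1.1. The next two lemmas hold for every $r$ and do not use nonlinearity.

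**Lemma 6.1.** *Let $g$ be a $\mathcal C^1$ embedding of a compact interval containing the intervals $I_{w_n}$. Suppose that $g(I_{w_n})\subseteq\hat I_{v_n}$ and $|I_{w_n}|\asymp|\hat I_{v_n}|\to0$. Then a subsequence of $g_n=\hat\varphi_{v_n}^{-1}g\varphi_{w_n}$ converges in $\mathcal C^1$ to a limit embedding.*

*Proof.* Write $g_n=\hat\Phi_{v_n}^{-1}G_n\Phi_{w_n}$, where $G_n:I\to I$ is an affine rescaling of $g|_{I_{w_n}}$. Then $|DG_n|\asymp1$, and the oscillation of $DG_n$ tends to $0$ by uniform continuity of $Dg$. So along a subsequence $G_n$ converges in $\mathcal C^1$ to a nonconstant affine map. Along a further subsequence the final blocks of $w_n$ and $v_n$ of each length stabilize, and Theorem 1.1 applies. ∎

**Lemma 6.2.** *Let $C,\hat C$ have equal dimension, and let $g$ be as in Corollary 5.2. Then some limit embedding takes $C$ onto a relatively open subset of $\hat C$.*

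*Proof.* Put $E=C\cap g^{-1}\hat C$, and fix a word $u$ with $\hat I_u\subset(0,1)$. Since $g$ preserves $H^d$-null sets in both directions, we can choose $x\in E$ such that:

- $x$ is a density point of $E$ along cylinders;
- $g(x)$ is a density point of $g(E)$ along cylinders;
- the address of $g(x)$ contains $u$ infinitely often.

Let $v_n$ be the prefixes of that address which precede the occurrences of $u$. Then $g(x)$ is at distance $\gtrsim|\hat I_{v_n}|$ from the ends of $\hat I_{v_n}$. So there are cylinders $C_{w_n}\ni x$ satisfying the hypotheses of Lemma 6.1. Let $g_n\to e$ along a subsequence.

By density, every point of $C$ is a limit of points $x_n\in\varphi_{w_n}^{-1}E$. These have $g_n(x_n)\in\hat C$, so $e(C)\subseteq\hat C$.

Likewise, every $z\in\hat C$ is a limit of points $z_n\in\hat\varphi_{v_n}^{-1}g(E)$. If $z$ is interior to $e(I)$, then eventually $z_n\in g_n(I)$, and hence $z_n\in g_n(C)$ because $g$ is injective. So $z\in e(C)$.

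It follows that $e(C_w)$ is open in $\hat C$ whenever $I_w\subset(0,1)$. By (1.1), $e\circ\varphi_w$ is again a limit embedding. ∎

*Proof of Theorem 2.1.* Corollary 5.2 and Lemma 6.2 show that (i) implies (ii). Theorem 1.1 shows that (ii) implies (iii). Clearly (v) implies (iv), and (iv) implies (i).

Assume (iii), with embedding $e$. Being open and compact, $e(C)$ is a disjoint union of cylinders $\hat C_{v_1},\dots,\hat C_{v_m}$, which we list from left to right.

Suppose $\hat C$ is binary. By repeatedly splitting a cylinder in two, partition $\hat C$ into exactly $m$ cylinders $\hat C_{u_1},\dots,\hat C_{u_m}$, again listed from left to right. The maps
$$\hat\varphi_{u_i}\hat\varphi_{v_i}^{-1}:\hat I_{v_i}\to\hat I_{u_i}$$
are increasing and $\mathcal C^r$. Interpolating across the $m-1$ intervening intervals gives a diffeomorphism $e(I)\to I$ which takes $e(C)$ onto $\hat C$. Composing it with $e$ proves (v).

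For general $\hat C$, list the cylinders $\hat C_{0^ni}$ ($n\ge0$, $i\ne0$) in order of length as $V_1,V_2,\dots$. They partition $\hat C$ minus one point. The list
$$\hat C_{v_2},\dots,\hat C_{v_m},\ \hat\varphi_{v_1}V_1,\ \hat\varphi_{v_1}V_2,\dots$$
partitions $e(C)$ minus one point. Map its $j$th member onto $V_j$ by changing the prefix, and match the two omitted points. In either list the $j$th member has diameter $\asymp\operatorname{diam}V_j$, and its points are at distance $\asymp\operatorname{diam}V_j$ from the points of all later members. So this bijection is bi-Lipschitz, which proves (iv). ∎

If the given map is $\mathcal C^1$, a finiteness argument in the spirit of [CP] shows that it is itself smooth on the Cantor set.

**Theorem 6.3 (rigidity of $\mathcal C^1$ maps).** *Let $C,\hat C$ be $\mathcal C^r$ hyperbolic Cantor sets, for any $r$ as in §1. If a $\mathcal C^1$ embedding $g:I\to I$ takes $C$ onto a relatively open subset of $\hat C$, then $g$ agrees on $C$ with a $\mathcal C^r$ embedding.*

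*Proof.* First note that there is $\delta\in(0,1)$ such that any diffeomorphism $h$ of $I$ with $h(C)=C$ and $|Dh-1|\le\delta$ is the identity on $C$. Indeed, if $h(C_w)=C_w$, then $h$ fixes the ends of $I_w$ and moves its points by at most $\delta|I_w|$. For small $\delta$ this is less than the gaps between the children of $C_w$, so $h$ preserves each child. The claim follows by induction.

For each $w$, let $\hat C_v$ be the smallest cylinder containing $g(C_w)$, and put $g_w=\hat\varphi_v^{-1}g\varphi_w$. We have $|\hat I_v|\asymp|I_w|$, and $g(C_w)$ is at distance $\gtrsim|I_w|$ from the rest of $\hat C$. So $g_w(C)$ is a union of cylinders of bounded length, and only finitely many such images occur.

If there were infinitely many distinct restrictions $g_w|_C$, Lemma 6.1 would give two with the same image and with $h=g_w^{-1}g_{w'}$ satisfying $|Dh-1|\le\delta$. This contradicts the first paragraph.

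Hence for $n$ large, each restriction $g_w|_C$ with $|w|=n$ occurs for infinitely many words. By Lemma 6.1 it is the restriction of a limit embedding $e_w$. Thus $g=\hat\varphi_ve_w\varphi_w^{-1}$ on $C_w$. These finitely many $\mathcal C^r$ embeddings agree with $g$ at the ends of the intervals $I_w$, and we interpolate between them. ∎

**Corollary 6.4 (highest smoothness).** *Let $C$ be a nonlinear binary $\mathcal C^2$ set which is bi-Lipschitz homeomorphic to a binary $\mathcal C^r$ set $\hat C$, where $2\le r\le\infty$. Then the limit sets of $C$, with their own coding, are $\mathcal C^r$ hyperbolic Cantor sets.*

*Proof.* Theorem 2.1 gives a $\mathcal C^2$ diffeomorphism $g$ with $g(C)=\hat C$. After reflecting $\hat C$ if necessary, $g$ is increasing. By Theorem 6.3, each $g\varphi_ig^{-1}$ agrees on $\hat C$ with a $\mathcal C^r$ embedding $\tilde\varphi_i$.

The intervals $\tilde\varphi_w(I)=g(I_w)$ shrink exponentially, so by bounded distortion the $\tilde\varphi_i$ form a hyperbolic system. Its cylinders are the sets $g(C_w)$. Since $g$ is $\mathcal C^1$, it has the same coded limit sets as $C$. Now apply Theorem 1.1 to this system. ∎

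## §7. Flexibility in the remaining cases

**Theorem 7.1 (flexibility).** *Let $C$ be a binary $\mathcal C^r$ set, $r\ne\omega$. Suppose either that $r=1+\gamma$ with $0<\gamma\le1$, or that $r\ge2$ and $C$ is not nonlinear. Then there are binary $\mathcal C^r$ sets $C(t)$, $0\le t\le1$, all conjugate to $C$ by bi-Lipschitz homeomorphisms of $I$, of which only countably many are $\mathcal C^1$ diffeomorphic to any given binary set.*

The construction changes the proportions of the gaps, as do the examples in [ABRS].

*Proof.* In the second case we may assume, by Lemma 2.2, that $C$ is flat.

*Construction.* Let $G$ be the gap between $I_0$ and $I_1$, and put $G_w=\varphi_w(G)$. Fix a nonzero $\mathcal C^\infty$ function $\chi\ge0$ with compact support in $G$. Define $\rho_t=1+t\chi\circ\varphi_w^{-1}$ on $G_w$ when $w$ ends in $0$, and $\rho_t=1$ elsewhere. Then
$$\rho_t\circ\varphi_0=(1+t\chi)\rho_t,\qquad\rho_t\circ\varphi_1=\rho_t.$$
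The map $h_t(x)=\int_0^x\rho_t\big/\int_0^1\rho_t$ is bi-Lipschitz. Let $C(t)=h_t(C)$, with branches $h_t\varphi_ih_t^{-1}$. These are Lipschitz maps whose derivatives almost everywhere are $\theta_i\circ h_t^{-1}$, where
$$\theta_0=(1+t\chi)D\varphi_0,\qquad\theta_1=D\varphi_1.$$
So the branches are $\mathcal C^1$, and they are hyperbolic because $h_t$ is bi-Lipschitz. When $r=1+\gamma$ they are $\mathcal C^r$, since $\theta_i$ is $\gamma$-Hölder and $h_t^{-1}$ is Lipschitz.

*Smoothness in the flat case.* It suffices to treat $r=k$ or $k+\gamma$ with $2\le k<\infty$. Let $\theta$ be $\theta_0$ or $\theta_1$. We have $D\theta=0$ on $C$. Since $C$ is perfect, $D^j\theta=0$ on $C$ for $1\le j\le k-1$.

Rescale the gaps $G_w$ and $h_t(G_w)$ to unit length. In these coordinates $\theta$ differs from a constant by $o(|G_w|^{k-1})$ in $\mathcal C^{k-1}$, and by $O(|G_w|^{k-1+\gamma})$ in $\mathcal C^{k-1+\gamma}$ if $r=k+\gamma$. By Theorem 1.1, the rescaled maps $h_t^{-1}$ are bounded in $\mathcal C^r$, uniformly in $w$. So the same estimates hold for $\theta\circ h_t^{-1}$.

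Return to the original coordinates. Let $\zeta_w$ equal $D(\theta\circ h_t^{-1})$ on $h_t(G_w)$, and $0$ elsewhere. Its derivatives of orders $0,\dots,k-2$ vanish at the ends of that gap, so it is $\mathcal C^{k-2}$ on $I$. Its $\mathcal C^{k-2}$ norm tends to $0$ as $|w|\to\infty$. If $r=k+\gamma$, the $\gamma$-Hölder constants of $D^{k-2}\zeta_w$ are also bounded.

Since the supports are disjoint, $\zeta=\sum_w\zeta_w$ is $\mathcal C^{k-2}$, respectively $\mathcal C^{k-2+\gamma}$. The function $\theta\circ h_t^{-1}$ is Lipschitz and $C(t)$ has zero length, so this function is a primitive of $\zeta$. Hence the branches are $\mathcal C^r$.

*Inequivalence.* With $y=(\dots000)$, put
$$\tau(t)=\lim_{n\to\infty}\frac{|h_t(G_{0^n0})|}{|h_t(G_{0^n1})|}=\frac{\int_{G_0}\rho_t\,D\Phi^y}{\int_{G_1}D\Phi^y}.$$
This is strictly increasing in $t$.

Suppose a $\mathcal C^1$ diffeomorphism $g$ of $I$ takes $C(t)$ onto a given binary set $\hat C$, and let $i=g(0)\in\{0,1\}$. The images of the two gaps above are gaps of $\hat C$ whose length ratio still tends to $\tau(t)$. Their lengths are comparable to their distances from the endpoint $i$. So they have the form $\hat G_{i^mu}$ and $\hat G_{i^mu'}$, with $m\to\infty$ and $u,u'$ of bounded length.

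Passing to a subsequence, we see that $\tau(t)$ is the ratio of the lengths of two gaps of $\hat C^{\dots000}$ or of $\hat C^{\dots111}$. There are only countably many such ratios. ∎

### Concluding remarks

For binary $\mathcal C^r$ sets with $2\le r\le\infty$, Theorems 2.1 and 7.1 give a dichotomy. A bi-Lipschitz class which contains a nonlinear set is a single $\mathcal C^r$ diffeomorphism class. Every other bi-Lipschitz class contains uncountably many $\mathcal C^1$ classes.

The smooth map in Theorem 2.1 cannot in general be the given one. For instance, exchanging the two children of each cylinder $C_{0^n1}$ defines a bi-Lipschitz homeomorphism of a binary set which is not monotone near $0$.

If all branches of both sets are Möbius maps, as for continued fractions with finitely many allowed digits, then so are all limit embeddings. In that case (iii) holds with a Möbius map.

For bi-Lipschitz maps it does not matter which of the two sets is assumed nonlinear. For maps which are only Lipschitz, the proof uses nonlinearity of the domain. We do not know whether nonlinearity of the target alone suffices.

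## References

[ABRS] A. Algom, S. Ben Ovadia, F. Rodriguez Hertz, M. Shannon, *How linear can a non-linear hyperbolic IFS be?*, arXiv:2410.22145.

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures*, arXiv:2306.01275.

[BF] T. Bedford, A. M. Fisher, *Ratio geometry, rigidity and the scenery process for hyperbolic Cantor sets*, Ergodic Theory Dynam. Systems 17 (1997). Numbering follows arXiv:math/9405217.

[BK] R. Balka, T. Keleti, *Lipschitz images and dimensions*, Adv. Math. 446 (2024), 109669.

[CP] D. Cooper, T. Pignataro, *On the shape of Cantor sets*, J. Differential Geom. 28 (1988), 203–221.

[DS] G. David, S. Semmes, *Fractured Fractals and Broken Dreams*, Oxford University Press, 1997.

[DWXX] J. Deng, Z.-Y. Wen, Y. Xiong, L.-F. Xi, *Bilipschitz embedding of self-similar sets*, J. Anal. Math. 114 (2011).

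[FM] K. J. Falconer, D. T. Marsh, *On the Lipschitz equivalence of Cantor sets*, Mathematika 39 (1992), 223–233.

[G] A. Gáspár, *Lipschitz surjections between self-similar sets*, arXiv:2608.16471.

[GR] A. Gogolev, F. Rodriguez Hertz, *Smooth rigidity for very non-algebraic expanding maps*, J. Eur. Math. Soc. 25 (2023).

[LM] M. Llorente, P. Mattila, *Lipschitz equivalence of subsets of self-conformal sets*, Nonlinearity 23 (2010), 875–882.

[MPU] R. D. Mauldin, F. Przytycki, M. Urbański, *Rigidity of conformal iterated function systems*, Compositio Math. 129 (2001).

[PT] F. Przytycki, F. Tangerman, *Cantor sets in the line: scaling functions and the smoothness of the shift-map*, Nonlinearity 9 (1996).

[RX] H.-J. Ruan, J.-C. Xiao, *From Lipschitz embedding to Lipschitz equivalence between dust-like self-similar sets*, arXiv:2508.07670.

[Su 1] D. Sullivan, *Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets*, Proc. Sympos. Pure Math. 48 (1988), 15–23.

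[Su 2] D. Sullivan, *Quasiconformal homeomorphisms in dynamics, topology, and geometry*, Proc. ICM Berkeley 1986.

[X] L.-F. Xi, *Quasi-Lipschitz equivalence of fractals*, Israel J. Math. 160 (2007).
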